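\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Tt}{\mathcal{T}}
\newcommand{\Uu}{\mathcal{U}}
\newcommand{\Ww}{\mathcal{W}}
\newcommand{\Yy}{\mathcal{Y}}
\newcommand{\Ss}{\mathcal{S}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\om}{\omega}
\newcommand{\sub}{\subseteq}
\newcommand{\OR}{\mathrm{Ord}}
\newcommand{\Ult}{\mathrm{Ult}}
\newcommand{\crit}{\mathrm{crit}}
\newcommand{\lh}{\mathrm{lh}}
\newcommand{\rg}{\mathrm{range}}
\newcommand{\CBH}{\mathsf{CBH}}
\newcommand{\PFA}{\mathsf{PFA}}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{dfn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{remark}
\newtheorem{clm}{Claim}
\newtheorem*{sclm}{Subclaim}

\title{Cofinal branches through nice iteration trees on $V$}
\author{Claude}
\date{Autonomous unpublished manuscript}

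\begin{document}
\maketitle

\begin{abstract}
Let $\Tt$ be a normal iteration tree on $V$ of limit length, built from nice extenders. We show that $\Tt$ has exactly one cofinal wellfounded branch, unless there is a square sequence at the cofinality of its length. Hence $V$ is fully iterable for such trees above any strongly compact cardinal, and outright under $\PFA$. We also show that given a Woodin cardinal $\delta$, full iterability fails after some forcing of size at most $\delta$. So large cardinals do not decide the cofinal branches hypothesis for these trees.
\end{abstract}

\section{Introduction}

Suppose $S$ is the background universe of a fully backgrounded $L[\mathbb E]$-construction. Almost everything one can prove about the construction depends on an iteration strategy for $S$. For the fine structure of its levels, it is enough to iterate countable hulls of $S$ through $\om_1+1$ stages \cite{fsit}. To compare the construction with a mouse of size $\upsilon$, as Schlutzenberg and Steel do in \cite{ss}, one needs $\upsilon^++1$ stages, and $\upsilon$ is arbitrary. The natural source of such strategies is the cofinal branches hypothesis of Martin and Steel \cite{it}, which says that $V$ itself can always be iterated. We determine the status of this hypothesis for normal trees, of all lengths, whose extenders are nice in the sense of \cite{cpmp}.\footnote{We treat only normal trees with total short extenders. The trees produced in \cite{ss} need not be normal, although they can be taken normalizable when the construction is normal. We prove nothing about $K^c$-constructions or long extenders.} It holds above a strongly compact cardinal, it follows from $\PFA$, and it can be forced to fail.

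Martin and Steel reduced the case of countable trees to the uniqueness of wellfounded branches, and Woodin showed that uniqueness also handles long trees above a supercompact cardinal (see \cite{cpmp}). Uniqueness was left as a hypothesis, and we have to prove it here. For general extenders both existence and uniqueness can fail, by examples of Woodin and of Neeman and Steel \cite{ns}; lower bounds for failures of uniqueness are in \cite{st}. Neeman \cite{neeman} obtained enough iterability for mice in the region of a Woodin limit of Woodin cardinals. It is well known that full iterability fails in certain canonical inner models (see \cite{sile}). Our forcing argument moves this failure into universes with arbitrary large cardinals.

\emph{Notation \& Definitions:} We work in $\mathsf{ZFC}$. All extenders are short. For \emph{coarse premouse} and \emph{plus two}, see \cite{it}. The models, extenders and embeddings of an iteration tree $\Tt$ are denoted $M_\alpha$, $E_\alpha$ and $i_{\alpha\beta}$. We write $\alpha^*$ for the $\Tt$-predecessor of $\alpha+1$, and set $\kappa_\alpha=\crit(E_\alpha)$, $\lambda_\alpha=\lh(E_\alpha)$ and $\delta_\alpha=\sup_{\xi<\alpha}\lambda_\xi$. In a \emph{putative} tree, a last model of successor index is allowed to be illfounded. A branch of limit order type is \emph{maximal} iff it is not of the form $[0,\eta)_\Tt$. We say $\Tt$ is \emph{above $\gamma$} iff every $\kappa_\alpha>\gamma$, and \emph{based on $V_\nu$} iff every $E_\alpha\in i_{0\alpha}(V_\nu)$. The principle $\square(\tau)$ asserts that there is a coherent sequence of clubs $C_\xi\sub\xi$, for limit $\xi<\tau$, which has no thread. Countability and cofinality are computed in $V$ unless we say otherwise.

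\section{Main result}

\begin{dfn}[Nice]
An extender $E$ is \emph{nice} iff $\lambda=\lh(E)$ is inaccessible and not measurable, $\crit(E)<\lambda<i_E(\crit(E))$, and $V_\lambda\sub\Ult(V,E)$. A putative tree is \emph{nice} iff each $E_\alpha$ is nice in $M_\alpha$, the $\lambda_\alpha$ strictly increase, and $\alpha^*$ is always the least $\beta$ such that $\kappa_\alpha<\lambda_\beta$.

$\CBH$ asserts that every putative nice tree on $V$ has wellfounded models, and has a cofinal wellfounded branch if its length is a limit. \emph{$\CBH$ above $\gamma$} is the same statement for trees above $\gamma$.
\end{dfn}

\begin{rem}\label{rem:basic}
We use the following standard properties of a nice tree. For $\xi\le\alpha$, the models $M_\xi$ and $M_\alpha$ have the same $V_{\lambda_\xi}$. We have $\delta_{\alpha^*}\le\kappa_\alpha<\lambda_{\alpha^*}$. Every element of $M_\alpha$ is $i_{0\alpha}(f)(a)$ for some $f\in M_0$ and $a\in[\delta_\alpha]^{<\om}$.
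\end{rem}

\begin{prop}[Martin--Steel, {\cite[Theorem 3.12]{it}}]\label{prop:ms}
Let $\pi:R\to V_\Theta$ be an elementary embedding of coarse premice, with $R$ countable. Let $\Uu$ be a countable putative plus two tree on $R$. Then either the last model of $\Uu$, or the direct limit along some maximal branch of $\Uu$, is \emph{$\pi$-realizable}. That is, it has an elementary embedding $\sigma$ into $V_\Theta$ such that $\sigma\circ i=\pi$, where $i$ is the iteration map.
\end{prop}

\begin{thm}[Main Theorem]\label{thm:main}\
\begin{enumerate}
\item[(a)] Let $\Tt$ be a putative nice tree on $V$. Then all its models are wellfounded. Suppose its length is a limit, of cofinality $\tau$, and let $\kappa$ be the least critical point used in $\Tt$. Then $\Tt$ has at most one cofinal wellfounded branch. If it has none, then $\tau\ge\kappa$ and $\square(\tau)$ holds.
\item[(b)] $\CBH$ holds above every strongly compact cardinal, and $\PFA$ implies $\CBH$.
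\item[(c)] Let $\delta$ be Woodin and $\gamma<\delta$. Then some forcing of size $\le\delta$ adds no element to $V_\gamma$ and forces that $\CBH$ above $\gamma$ fails.
\item[(d)] Suppose some Woodin cardinal is the critical point of a nice extender. Then there is a stack $\langle\Tt_0,\Tt_1,\Tt_2\rangle$ on $V$ such that $\Tt_0$ is nice and linear, $\Tt_1$ uses a single extender, whose length is inaccessible and equal to its strength in its model, and $\Tt_2$ is nice and has two cofinal wellfounded branches.
\end{enumerate}
\end{thm}

By uniqueness, $\CBH$ is equivalent to the existence of a full iteration strategy for nice trees on $V$. By copying, it gives such a strategy for every coarse premouse which embeds elementarily into a rank initial segment of $V$. By (c), strong compactness in (b) cannot be replaced by a property such as hugeness, which is witnessed in some $V_\gamma$. Part (d) shows that uniqueness needs more than the closure of each ultrapower in the model providing the extender.

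\begin{proof}[Proof of Theorem \ref{thm:main}]
Most of the work goes into uniqueness for countable trees. Suppose $b\ne c$ are cofinal branches and $c$ is wellfounded. At a node $\beta\in b$, we replace the earlier models by small hulls, whose collapses belong to $M_\beta$. From these, $M_\beta$ computes a hull of $M_c$, of some height $\rho_\beta$. If the small hulls are universal enough, the ordinals $\rho_\beta$ descend along $b$. The computation uses a countable sequence which need not belong to $M_\beta$, so we first show that every such sequence is generic over $M_\beta$ in a strong sense.

In Claims \ref{clm:cover}--\ref{clm:exist}, $\Tt$ is a countable putative nice tree on $V$, and $\theta$ is the least $\alpha$ for which $E_\alpha$ is undefined. Fix $\Theta$ such that $V_\Theta\prec_{\Sigma_{100}}V$ and the cofinality of $\Theta$ exceeds the rank of $\langle E_\alpha\rangle_{\alpha<\theta}$. In Claims \ref{clm:cover}--\ref{clm:unique} we regard $\Tt$ as a tree on $V_\Theta$. Its wellfounded models and branch models are then sets, of height $\Theta$.

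\begin{clm}\label{clm:cover}
Let $\eta<\theta$. Every countable subset of $M_\eta$ is included in the range of a function in $M_\eta$ with domain $\max(\om,\delta_\eta)$. Moreover $\delta_\eta<\lambda_\eta$, so $\lambda_\eta$ has uncountable cofinality.
\end{clm}

\begin{proof}
The first statement follows from \ref{rem:basic}, since $M_0$ is closed under $\om$-sequences. Suppose $\delta_\eta=\lambda_\eta$. Then $\eta$ is a limit, so $\lambda_\eta=i_{\xi\eta}(\lambda)$ for some $\xi<_\Tt\eta$ and some $\lambda$ which is regular and not measurable in $M_\xi$. Each $\kappa_\alpha$ is measurable in $M_{\alpha^*}$. So no critical point along $[\xi,\eta)_\Tt$ is the current image of $\lambda$, and $i_{\xi\eta}$ is continuous at $\lambda$. Hence $\lambda$ has countable cofinality. Also $\delta_\xi\le\crit(i_{\xi\eta})<\delta_\eta$, which gives $\crit(i_{\xi\eta})<\lambda$. So $\lambda>\delta_\xi$, contradicting the first statement for $M_\xi$.
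\end{proof}

Through Claim \ref{clm:unique}, assume that $\Tt$ has limit length $\theta$.

\begin{dfn}[System]\label{dfn:system}
A \emph{base} is a sequence $\langle Z_\alpha\rangle_{\alpha<\theta}$, where $Z_\alpha=Z\cap M_\alpha$ for some countable $Z\prec H_{\Theta^+}$ with $\Tt\in Z$. A base comes with an enumeration of each $Z_\alpha$ in type $\om$, and with a real $r$. The real records the tree order, the positions of the $E_\alpha$, and all equations $y=i_{\xi\eta}(y')$ and $y=i_{\alpha^*,\alpha+1}(f)(a)$ which hold between listed elements.

Fix a base. A \emph{hull} of $M$ is an elementary substructure of $M$, or of $H_\gamma^M$ for some regular cardinal $\gamma$ of $M$. For $\beta<\theta$ let
\[J_\beta=\{\alpha<\theta\mid\alpha^*<\beta\le\alpha\}.\]
A \emph{$\beta$-system} is a tuple $\Yy=(Y_\beta,\langle Y^\alpha\rangle_{\alpha\in J_\beta})$ such that:
\begin{itemize}
\item[(i)] $Y_\beta$ is a hull of $M_\beta$ and $Z_\beta\sub Y_\beta$;
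\item[(ii)] $Y^\alpha$ is a hull of $M_{\alpha^*}$ and $Z_{\alpha^*}\sub Y^\alpha$;
\item[(iii)] $Y^\alpha\cap V_{\kappa_\alpha+1}=Y_\beta\cap V_{\kappa_\alpha+1}$.
\end{itemize}
It generates sets $Y_\eta\sub M_\eta$ for $\eta\in(\beta,\theta)$. Writing $Y^\alpha=Y_{\alpha^*}$ when $\alpha^*\ge\beta$, let
\[Y_{\alpha+1}=\{i_{\alpha^*,\alpha+1}(f)(a)\mid f\in Y^\alpha,\ a\in Y_\alpha\cap[\lambda_\alpha]^{<\om}\}.\]
For limit $\eta$, let $Y_\eta$ be the union of the sets $i_{\xi\eta}[Y_\xi]$ for $\beta\le\xi<_\Tt\eta$. Define $Y_c\sub M_c$ likewise for a cofinal wellfounded branch $c$. All these sets increase when $Y_\beta$ and the $Y^\alpha$ increase.

The \emph{data} of $\Yy$ are the transitive collapses of $Y_\beta$ and of the $Y^\alpha$ for $\alpha\in J_\beta$, with the collapsed enumerations of $Z_\beta$ and the $Z_{\alpha^*}$.
\end{dfn}

\begin{clm}\label{clm:system}
Let $\Yy$ be a $\beta$-system, in $V$ or in a generic extension, and let $\beta\le\xi\le\eta<\theta$. Then $Y_\eta$ is a hull of $M_\eta$, $Z_\eta\sub Y_\eta$, and $Y_\eta\cap V_{\lambda_\xi}=Y_\xi\cap V_{\lambda_\xi}$. The collapses of the $Y_\eta$ and of $Y_c$, the induced maps between them, and the collapsed enumerations of the $Z_\eta$ are obtained from $r$ and the data by an absolute recursion.
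\end{clm}

\begin{proof}
We use induction on $\eta$, with bars denoting collapses. Let $\eta=\alpha+1$. By (iii) and induction, $Y^\alpha$ and $Y_\alpha$ have the same intersection with $V_{\kappa_\alpha+1}$. So $\bar E_\alpha$ applies to $\bar Y^\alpha$, and the shift lemma gives an elementary map on $\Ult(\bar Y^\alpha,\bar E_\alpha)$ with range $Y_{\alpha+1}$. Both $Y_{\alpha+1}\cap V_{\lambda_\alpha}$ and $Y_\alpha\cap V_{\lambda_\alpha}$ consist of the sets $i_{E_\alpha}(f)(a)\in V_{\lambda_\alpha}$ with $f\in Y_\alpha\cap V_{\kappa_\alpha+1}$ and $a\in Y_\alpha\cap[\lambda_\alpha]^{<\om}$. This gives the agreement.

For limit $\eta$, $\bar Y_\eta$ is the direct limit along the branch. Agreement persists because $\crit(i_{\xi'\eta})\ge\lambda_\xi$ for $\xi<\xi'<_\Tt\eta$. In both cases, $r$ tells us how to obtain each element of $Z_\eta$ from earlier listed elements.
\end{proof}

\begin{rem}\label{rem:cut}
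Suppose $Y_\beta\prec M_\beta$. Then $Y_\eta\prec M_\eta$ whenever $\beta\le_\Tt\eta$. Suppose also $Z_\beta\sub H\in Y_\beta$, where $H=H_\nu^{M_\beta}$ and $\nu$ is regular in $M_\beta$. If we replace $Y_\beta$ by $Y_\beta\cap H$, then $Y_\eta$ becomes $Y_\eta\cap i_{\beta\eta}(H)$ for $\beta\le_\Tt\eta$, and the other $Y_\eta$ do not change. This is an easy induction; note that for $\beta\le_\Tt\eta$ we have $E_\eta\in i_{\beta\eta}(H)$ by Claim \ref{clm:system}, so no generators are lost.
\end{rem}

\begin{dfn}[$\alpha$-hull]
For $\alpha<\theta$, use Claim \ref{clm:cover} to fix a function $z_\alpha\in M_{\alpha^*}$ with domain $\kappa_\alpha$ and $Z_{\alpha^*}\sub\rg(z_\alpha)$. An \emph{$\alpha$-hull} is a hull $Y$ of $M_{\alpha^*}$ such that $Y\in M_{\alpha^*}$ and
\[M_{\alpha^*}\models V_{\kappa_\alpha+1}\cup\{z_\alpha\}\sub Y\text{ and }|Y|=2^{\kappa_\alpha}.\]
Its \emph{type} is the collapse of $(Y,\in,z_\alpha)$. The set of all these types belongs to $V_{\lambda_{\alpha^*}}^{M_{\alpha^*}}$.
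\end{dfn}

\begin{rem}\label{rem:absorb}
If $Y_\beta=M_\beta$ and each $Y^\alpha$ is an $\alpha$-hull, then $\Yy$ is a $\beta$-system, and its data depend only on the types of the $Y^\alpha$. Given countable sets $X_\eta\sub M_\eta$ for $\eta\ge\beta$, there are $w_\alpha\in M_{\alpha^*}$ such that every system of this kind with $w_\alpha\in Y^\alpha$ for all $\alpha\in J_\beta$ has $X_\eta\sub Y_\eta$ for all $\eta$. To see this, take a second base which includes the $X_\eta$, let $w_\alpha$ be its version of $z_\alpha$, and apply Claim \ref{clm:system} to that base.
\end{rem}

\begin{dfn}
Let $M$ be transitive and $\PP\in M$. A filter $G\sub\PP$ is \emph{$\sigma$-generic} over $M$ iff there is a countable set $X\sub M$ of functions such that for every dense $D\sub\PP$ in $M$, we have $f(D)\in D\cap G$ for some $f\in X$.
\end{dfn}

\begin{rem}\label{rem:sigma}
Let $G,X$ be as above.

(i) Let $F\in M[G]$ be a function between two sets in $M$. Then $F$ is included in a union of countably many functions in $M$. For if $D_a$ is the set of conditions deciding $\dot F(a)$, we can use the functions sending $a$ to the value decided by $f(D_a)$, for $f\in X$.

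(ii) Let $k:\bar M\to M$ be elementary, with $\bar M$ transitive and $X\cup\{\PP\}\sub\rg(k)$. Then $\bar G=k^{-1}[G]$ is generic over $\bar M$, so $k$ extends to an elementary $k:\bar M[\bar G]\to M[G]$.
\end{rem}

For linear iterations of a measure, the next claim is part of the classical connection with Prikry forcing (see \cite{dehornoy}).

\begin{clm}\label{clm:generic}
Let $\eta<\theta$ and $x:\om\to M_\eta$. Then $x\in M_\eta[G]$ for some $G$ which is $\sigma$-generic over $M_\eta$ for a poset in $V_{\lambda_\eta}^{M_\eta}$.
\end{clm}

\begin{proof}
We use induction on $\eta$. For $\eta=0$ we have $x\in M_0$. For $\eta>0$ we may assume $x:\om\to\delta_\eta$, by \ref{rem:basic}.

Let $\eta=\alpha+1$, and take $G$ for $x$ over $M_\alpha$. Since $\lambda_\alpha$ is inaccessible in $M_\alpha$, the poset, its dense sets, a name for $x$, and suitable restrictions of the witnessing functions all belong to $V_{\lambda_\alpha}^{M_\alpha}=V_{\lambda_\alpha}^{M_\eta}$. So $G$ works over $M_\eta$.

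Now let $\eta$ be a limit. We use infinitary propositional formulas, built from atoms ``$\dot x(n)=\nu$'' by negation and set-sized disjunction, and coded so that proper subformulas have lower rank. Call a formula \emph{true} iff $x$ satisfies it. Let $\Phi_\gamma$ be the set of formulas in $V_\gamma^{M_\eta}$. A countable $X\sub M_\eta$ is \emph{$\gamma$-adequate} iff $\rg(x)\sub X$, and whenever $\Gamma\in M_\eta$ is a subset of $\Phi_\gamma$ with a true member, $f(\Gamma)$ is a true member of $\Gamma$ for some $f\in X$.

Suppose $X$ is $\gamma$-adequate and $k:\bar M\to M_\eta$ is elementary with $X\sub\rg(k)$. By induction on formulas,
\begin{equation}\label{eq:truth}
k^{-1}\circ x\models\varphi\iff x\models k(\varphi)\qquad\text{whenever }k(\varphi)\in\Phi_{\gamma+1}.
\end{equation}

\begin{sclm}
For every $\gamma<\Theta$ there is a $\gamma$-adequate set.
\end{sclm}

\begin{proof}
Assume this holds below $\gamma$. Fix a base with $\rg(x)\sub Z_\eta$. Let $\beta<_\Tt\eta$ be such that $\gamma\in\rg(i_{\beta\eta})$, say $\gamma=i_{\beta\eta}(\bar\gamma)$, and let
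\[t=\{\varphi\in V_{\bar\gamma}^{M_\beta}\mid i_{\beta\eta}(\varphi)\text{ is a true formula}\}.\]
We will show that $t$ belongs to a $\sigma$-generic extension of $M_\beta$.

For $\alpha\in J_\beta$ and $w\in M_{\alpha^*}$, let $S_\alpha^w$ be the set of types of $\alpha$-hulls containing $w$. Let $\Ss_\alpha=\{S_\alpha^w\mid w\in M_{\alpha^*}\}$. Then $\Ss_\alpha\in V_{\lambda_{\alpha^*}}^{M_{\alpha^*}}\sub M_\beta$. A \emph{box} is a product $\prod_{\alpha\in J_\beta}B_\alpha$ with each $B_\alpha\in\Ss_\alpha$. Any two boxes meet.

Consider the following parameters: the enumeration of $Z_\beta$; the sequence $\langle\Ss_\alpha\rangle_{\alpha\in J_\beta}$; and, for each $\alpha\in J_\beta$ and $n<\om$, an ordinal which $z_\alpha$ sends to the $n$th element of $Z_{\alpha^*}$. These form a countable sequence from $M_\beta$. By the induction on $\eta$, it belongs to $M_\beta[G]$ for some $\sigma$-generic $G$.

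With these parameters, any sequence $q=\langle q_\alpha\rangle_{\alpha\in J_\beta}$ of types determines the data of a $\beta$-system with $Y_\beta=M_\beta$. By Claim \ref{clm:system}, it therefore determines the induced map $i^q:M_\beta\to\bar Y_\eta$ and the collapse $x^q$ of $x$.

Let $\varphi\in V_{\bar\gamma}^{M_\beta}$ be a formula. Then $i_{\beta\eta}(\varphi)\in\Phi_{\gamma'+1}$ for some $\gamma'<\gamma$. Apply \ref{rem:absorb} to a $\gamma'$-adequate set. By (\ref{eq:truth}), we get a box such that for all $q$ in it,
\[x^q\models i^q(\varphi)\iff\varphi\in t.\]
This also holds for $q$ in generic extensions of $V$. Since boxes meet, the following holds in every generic extension of $V$:
\begin{equation}\label{eq:box}
\varphi\in t\iff\text{for some box $B$ and all }q\in B,\ x^q\models i^q(\varphi).
\end{equation}

By \ref{rem:cut}, in computing $x^q$ and $i^q(\varphi)$ we may replace $M_\beta$ by a fixed $H=H_\nu^{M_\beta}$ which includes $Z_\beta\cup V_{\bar\gamma}^{M_\beta}$. Let $g$ be $\mathrm{Col}(\om,H)$-generic over $V$. Then the right side of (\ref{eq:box}) is $\Sigma^1_2$ in a real of $M_\beta[G][g]$. Indeed, boxes and sequences $q$ are now coded by reals, the countably many ultrapowers and direct limits can be presented in a Borel way from $q$, and satisfaction is $\Pi^1_1$. Since $\om_1^{V[g]}<\Theta$, Shoenfield's theorem applies between $M_\beta[G][g]$ and $V[g]$. By homogeneity, $t$ is the set of $\varphi$ for which the right side of (\ref{eq:box}) is forced over $M_\beta[G]$. So $t\in M_\beta[G]$.

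In $M_\beta[G]$, choose an element of $\Gamma\cap t$ for each $\Gamma\in V_{\bar\gamma+1}^{M_\beta}$ which meets $t$. By \ref{rem:sigma}(i), this choice function is covered by a countable set $X_\beta$ of functions in $M_\beta$. Let $X$ be the union of $\rg(x)$ and the sets $i_{\beta\eta}[X_\beta]$, over all $\beta$ as above. Given $\Gamma\sub\Phi_\gamma$ in $M_\eta$ and a true member of it, both belong to $\rg(i_{\beta\eta})$ for some such $\beta$. So $X$ is $\gamma$-adequate.
\end{proof}

What remains is the argument for Bukovsk\'y's theorem \cite{bukovsky}, in the form given in \cite{ffs}. Let $\gamma=(\delta_\eta^+)^{M_\eta}$, let $\Phi$ be the set of formulas in $H_\gamma^{M_\eta}$, and let $X$ be $\gamma$-adequate. By Claim \ref{clm:cover}, take $X'\in M_\eta$ with $X\sub X'$ and $|X'|\le\delta_\eta$ in $M_\eta$. For $\Gamma\sub\Phi$ in $M_\eta$, let $\Gamma^*=\Gamma\cap\{f(\Gamma)\mid f\in X'\}$. Call a truth assignment \emph{good} iff it satisfies all the implications $\bigvee\Gamma\to\bigvee\Gamma^*$. The assignment given by $x$ is good.

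Let $\PP$ be the set of $\varphi\in\Phi$ satisfied by some good assignment in a sufficiently large collapse extension. Order $\PP$ by implication under all such assignments. By $\Sigma^1_1$ absoluteness we may collapse over either $V$ or $M_\eta$. So $\PP\in M_\eta$, and $\PP\in V_{\lambda_\eta}$ by Claim \ref{clm:cover}. The true formulas of $\Phi$ form a filter $G\sub\PP$, from which $x$ can be read off.

Let $D\in M_\eta$ be dense, and let $\psi=\neg\bigvee D^*\in\Phi$. No member of $D$ lies below $\psi$, so $\psi\notin\PP$, so $\psi$ is false. Thus $D$ has a true member, and $f(D)\in D\cap G$ for some $f\in X$. So $G$ is $\sigma$-generic, proving Claim \ref{clm:generic}.
\end{proof}

\begin{clm}\label{clm:unique}
$\Tt$ has at most one cofinal wellfounded branch.
\end{clm}

\begin{proof}
Let $b\ne c$ be cofinal branches, with $c$ wellfounded. We show that $b$ is illfounded. Fix a base. For a system $\Yy$, let $h(\Yy)$ be the order type of $Y_c\cap\OR$. It depends only on the data of $\Yy$.

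For each $\alpha<\theta$, working in $M_{\alpha^*}$, choose a regular $\gamma_\alpha$ and some $U^\alpha\prec H_{\gamma_\alpha}$ of size $<\lambda_{\alpha^*}$ which includes an $\alpha$-hull of every type. Its collapse $\bar U^\alpha$ belongs to $V_{\lambda_{\alpha^*}}^{M_{\alpha^*}}$. For $\beta\in b\setminus c$ let
\[\rho_\beta=h(M_\beta,\langle U^\alpha\rangle_{\alpha\in J_\beta}).\]
Since $c$ is closed and $\beta\notin c$, there is a unique $\alpha(\beta)\in J_\beta$ with $\alpha(\beta)+1\in c$. For $\alpha=\alpha(\beta)$ we have $\rho_\beta\le i_{\alpha^*,c}(\gamma_\alpha)<\Theta$, so $\rho_\beta\in M_\beta$.

Let $\beta<\eta$ be in $b\setminus c$, with a member of $c$ between them. It suffices to prove
\begin{equation}\label{eq:descent}
\rho_\eta<i_{\beta\eta}(\rho_\beta).
\end{equation}

Let $x:\om\to M_\eta$ list some $H=H_\nu^{M_\eta}\supseteq Z_\eta$ with $\nu$ regular in $M_\eta$, the enumeration of $Z_\eta$, and, for $\alpha\in J_\eta$, the model $\bar U^\alpha$ and its collapsed enumeration of $Z_{\alpha^*}$. By Claim \ref{clm:system} and \ref{rem:cut}, $\rho_\eta$ is obtained from $x$ and $r$ by an absolute recursion. Take $G$ for $x$ as in Claim \ref{clm:generic}. Let $X\sub M_\eta$ be a countable set containing the poset, the witnessing functions, a name for $x$, and every $x(n)$.

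We choose a $\beta$-system $\Yy$ with $Y_\beta=M_\beta$. For $\alpha\in J_\beta$ with $\alpha\ge\eta$, let $Y^\alpha=U^\alpha$; these do not affect the $Y_\xi$ for $\xi\le\eta$. For $\alpha\in J_\beta$ with $\alpha<\eta$, use \ref{rem:absorb} to choose $\alpha$-hulls $Y^\alpha$ so that
\[X\sub Y_\eta,\qquad\text{and}\qquad U^\alpha,\gamma_\alpha\in Y_{\alpha^*}\ \text{ for all }\alpha\in J_\eta\setminus J_\beta.\]
(For the latter $\alpha$ we have $\beta\le\alpha^*<\eta$.) Each chosen $\alpha$-hull has the same type as one included in $U^\alpha$, and making these substitutions does not change the data. By monotonicity,
\begin{equation}\label{eq:one}
h(\Yy)\le\rho_\beta.
\end{equation}

Let $k:\bar M\to M_\eta$ invert the collapse of $Y_\eta$. By Claim \ref{clm:system}, $k$ is the identity on $V_{\lambda_\beta}^{M_\beta}$. Define $\Ww=(W_\eta,\langle W^\alpha\rangle_{\alpha\in J_\eta})$ by $W_\eta=Y_\eta$ and
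\[W^\alpha=\begin{cases}U^\alpha&\text{if }\alpha\in J_\beta,\\ U^\alpha\cap Y_{\alpha^*}&\text{otherwise.}\end{cases}\]
We check that $\Ww$ is an $\eta$-system and that $W^\alpha$ collapses to $k^{-1}(\bar U^\alpha)$. In the first case, this holds because $\bar U^\alpha\in V_{\lambda_\beta}^{M_\beta}\sub Y_\eta$. In the second case, $W^\alpha\prec U^\alpha$ because $U^\alpha\in Y_{\alpha^*}$. Moreover $Y_{\alpha^*}$ and $Y_\eta$ agree below $\lambda_{\alpha^*}$. This gives \ref{dfn:system}(iii), and shows that the collapse of $U^\alpha$ maps $W^\alpha$ onto $\bar U^\alpha\cap Y_{\alpha^*}=\bar U^\alpha\cap Y_\eta$.

So the recursion which yields $\rho_\eta$ from $x$ yields $h(\Ww)$ from $k^{-1}\circ x$. By \ref{rem:sigma}(ii), $k$ extends to $\bar M[\bar G]$, and the extension sends $k^{-1}\circ x$ to $x$. Therefore
\begin{equation}\label{eq:two}
k(h(\Ww))=\rho_\eta.
\end{equation}

By induction, $W_\xi\sub Y_\xi$ for $\xi\ge\eta$, so $W_c\sub Y_c$. Let $\alpha=\alpha(\eta)$. Then $\alpha^*>\beta$, since $c$ meets the interval $(\beta,\eta)$. So $i_{\alpha^*,c}(\gamma_\alpha)$ belongs to $Y_c$, and it exceeds every ordinal in $W_c$. Hence
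\begin{equation}\label{eq:three}
h(\Ww)<h(\Yy).
\end{equation}

Finally, $\rg(i_{\beta\eta})\sub Y_\eta$, so $\bar\imath=k^{-1}\circ i_{\beta\eta}$ is defined and order preserving on the ordinals. By (\ref{eq:one})--(\ref{eq:three}),
\[\rho_\eta=k(h(\Ww))<k(\rho_\beta)\le k(\bar\imath(\rho_\beta))=i_{\beta\eta}(\rho_\beta).\]
This is (\ref{eq:descent}).
\end{proof}

We again regard $\Tt$ as a tree on $V$, of any countable length.

\begin{clm}\label{clm:exist}
All models of $\Tt$ are wellfounded. If $\Tt$ has limit length, then it has a cofinal wellfounded branch.
\end{clm}

\begin{proof}
This is the reduction of Martin and Steel; we include the argument.

First, for each $\alpha<\theta$, every function $F$ from a subset of $\mathcal P(\theta)$ into $M_\alpha$ is a union of countably many functions in $M_\alpha$. This goes by induction. For limit $\alpha$, partition the domain according to a node of $[0,\alpha)_\Tt$ from which $F(d)$ comes. At $\alpha+1$, write $F(d)=i_{\alpha^*,\alpha+1}(f_d)(a_d)$, and apply induction to $d\mapsto f_d$ and $d\mapsto a_d$. The pieces of the latter function lie in $V_{\lambda_\alpha}^{M_\alpha}\sub M_{\alpha+1}$.

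For each illfounded maximal branch $d$, choose increasing nodes $\alpha_n^d\in d$ and ordinals $\zeta_n^d\in M_{\alpha_n^d}$ whose images in $M_d$ decrease. Let $F_{n,\alpha}$ be the function $d\mapsto\zeta_n^d$, restricted to those $d$ with $\alpha_n^d=\alpha$. Split it into countably many pieces in $M_\alpha$. Increasing $\Theta$ if necessary, take $\pi:R\to V_\Theta$ with $R$ countable and with $\Tt$ and all these pieces in its range. Let $\bar\Tt$ be the collapse of $\Tt$. Each $\lambda_\beta$ has uncountable cofinality, so the $\kappa_\alpha$ with $\alpha^*\le\beta$ are bounded in $\lambda_\beta$. Thus $\Tt$ and $\bar\Tt$ are plus two.

Suppose $d$ is illfounded for $\Tt$, but its limit model in $\bar\Tt$ is $\pi$-realizable, by $\sigma$. Let $F_n$ be a piece of $F_{n,\alpha_n^d}$ with $d$ in its domain. Move $\pi^{-1}(F_n)$ along $d$ into the limit model and apply $\sigma$; call the result $F_n'$. The embeddings of $\Tt$ fix the domain of $F_n$ and all its elements. So $F_n'$ has the same domain as $F_n$, and by elementarity $F_{n+1}'<F_n'$ wherever both are defined. Then $\langle F_n'(d)\rangle_{n<\om}$ is a decreasing sequence of ordinals, a contradiction.

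By Claim \ref{clm:unique}, applied to initial segments of $\Tt$, any maximal branch which is cofinal in some $\eta<\lh(\Tt)$ is illfounded. So \ref{prop:ms} gives a cofinal wellfounded branch if $\lh(\Tt)$ is a limit. Otherwise it shows that the last model of $\bar\Tt$ is wellfounded. Since $\Theta$ can be taken arbitrarily large, so is the last model of $\Tt$.
\end{proof}

\begin{clm}
Parts (a) and (b) hold.
\end{clm}

\begin{proof}
We extend to long trees by hulls and threads, in the manner of \cite{pfa}. Let $\Tt$ be any putative nice tree on $V$, with least critical point $\kappa$.

Let $X\prec V_\Theta$, with $\Theta$ large and $\Tt\in X$. Let $Y_0=V$, and define $Y_\alpha$ for $\alpha\in X\cap\lh(\Tt)$ as in \ref{dfn:system}, using only nodes in $X$. As in Claim \ref{clm:system}, $X\cap M_\alpha\sub Y_\alpha\prec M_\alpha$, and the collapses form a putative nice tree $\Tt_X$ on $V$, with critical points $\ge\kappa$. (It is the copy onto $V$ of the collapse of $\Tt$.) A last model of $\Tt$ is wellfounded iff that of $\Tt_X$ is. A cofinal branch $b\in X$ of $\Tt$ is wellfounded iff the branch of $\Tt_X$ given by $b\cap X$ is. Taking $X$ countable, Claims \ref{clm:unique} and \ref{clm:exist} give the wellfoundedness of the models and the uniqueness in (a).

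Now let $\lh(\Tt)$ be a limit, of cofinality $\tau$. If $|X|<\kappa$, then $\Tt_X$ has a cofinal wellfounded branch. For after collapsing $|X|$ to $\om$, the tree lifts to a countable nice tree on the extension, with the same ordinals in its direct limits. By Claims \ref{clm:unique} and \ref{clm:exist} it has a unique cofinal wellfounded branch there, and by homogeneity this branch is in $V$.

\emph{Case 1: $\tau=\om$.} Take $X$ countably closed, of size $2^{\aleph_0}$. The wellfounded branch of $\Tt_X$ generates a cofinal branch $b$ of $\Tt$. A countable cofinal subset of $b$ belongs to $X$. So $b\in X$, and $b$ is wellfounded.

In the remaining cases, every cofinal branch is automatically wellfounded.

\emph{Case 2: $\om<\tau<\kappa$.} Take $X$ of size $\tau$, cofinal in $\lh(\Tt)$. A cofinal branch of $\Tt_X$ generates one of $\Tt$.

\emph{Case 3: $\tau\ge\kappa$ and $\square(\tau)$ fails.} Let $e:\tau\to\lh(\Tt)$ be increasing, continuous and cofinal. For limit $\xi<\tau$, let $C_\xi=\{\zeta\mid e(\zeta)<_\Tt e(\xi)\}$ if this set is unbounded in $\xi$. Otherwise $\xi$ has cofinality $\om$, and we let $C_\xi$ be any cofinal subset of type $\om$. Branches are closed, so this sequence is coherent. Let $C$ be a thread. Every initial segment $C\cap\xi=C_\xi$ of type $>\om$ is of the first kind, so $e[C]$ generates a cofinal branch.

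This proves (a). Part (b) follows, since $\square(\tau)$ fails for regular $\tau$ above a strongly compact cardinal (essentially Solovay \cite{solovay}), and for all regular $\tau\ge\om_2$ under $\PFA$ (Todor\v cevi\'c \cite{todorcevic}).
\end{proof}

\begin{rem}\label{rem:woodin}
For (c) we need Woodin's genericity iteration theorem (see \cite{farah} or \cite[\S 7.2]{outline}), in the following form. Let $\delta$ be Woodin, $\gamma<\delta$ and $A\sub\delta$. Suppose every nice tree on $V$ above $\gamma$, based on $V_\delta$, of limit length $\le\delta^+$, has a cofinal wellfounded branch. Then there is an iteration map $i:V\to P'$, with critical point above $\gamma$, such that $\delta<i(\delta)<\delta^+$ and $A$ is generic over $P'$ for a forcing which in $P'$ is $i(\delta)$-cc and has size $\le i(\delta)$.

The usual construction gives a nice tree if it is run as follows. First iterate one nice extender in $V_\delta$, with critical point above $\gamma$, linearly $\delta+1$ times. Then use the extender algebra with $\delta$ generators at the image of $\delta$, with axioms from the nice extenders whose critical points exceed the lengths used in that linear part. At each stage, among the extenders $E$ inducing an axiom false of $A$, minimize first $\lambda=\lh(E)$ and then $(\lambda^+)^{\Ult(M_\alpha,E)}$. The lengths increase, because a later candidate of length $\le\lambda_\alpha$ would belong to $\Ult(M_\alpha,E_\alpha)$, and so would have been preferred to $E_\alpha$.
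\end{rem}

\begin{clm}
Part (c) holds.
\end{clm}

\begin{proof}
Let $\Psi(\nu)$ be the following statement: in every extension by a forcing of size $\le\nu$ which leaves $V_\gamma$ unchanged, every nice tree on the universe above $\gamma$, based on $V_\nu$, of limit length $\le\nu^+$, has a cofinal wellfounded branch. We must refute $\Psi(\delta)$, so suppose it holds.

Let $A\sub\delta$ code $V_\delta$. Consider the models $P=L[B]$, for $B$ a set of ordinals, such that $A\in P$ and $P\models\Psi(\delta)$. There are such models: let $B$ code a sufficiently large rank initial segment of $V$. Choose one with $(\delta^+)^P$ least.

Since $V_\delta\in P$, $\delta$ is Woodin in $P$. Apply \ref{rem:woodin} inside $P$ to get $i:P\to P'$. Then $P'\models\Psi(i(\delta))$. The model $Q=P'[A]=L[i(B),A]$ is an extension of $P'$ by a forcing of size $\le i(\delta)$, and both models have the true $V_\gamma$. Any extension of $Q$ by a forcing of size $\le\delta$ is again an extension of $P'$ by a forcing of size $\le i(\delta)$. So $Q\models\Psi(\delta)$. But $i(\delta)$ is a cardinal of $Q$, so
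\[(\delta^+)^Q\le i(\delta)<(\delta^+)^P,\]
contradicting the choice of $P$.
\end{proof}

\begin{clm}
Part (d) holds.
\end{clm}

\begin{proof}
We adapt the counterexample of Woodin and of Neeman and Steel \cite{ns}, obtaining its countable cofinality from a linear iteration. Let $\Tt_0$ iterate the given extender $\om$ times, with last model $N$. Let $\delta$ be the image of the Woodin cardinal. The critical sequence $\langle\epsilon_n\rangle_{n<\om}$ is cofinal in $\delta$. In $N$, $\delta$ is Woodin and measurable, so there are $\kappa<\delta$ and a $(\kappa,\delta)$-extender $F$ of strength $\delta$. Let $\Tt_1$ use $F$, giving $j:N\to M$. Let $A=\{(a,X)\mid X\in F_a\}\sub V_\delta^N$.

We build a nice alternating chain on $N$ by the method of \cite{pd}. In $N$, for $\beta>0$, let $t_\beta\sub V_\delta$ be the theory of $(V_{\delta+\om\beta},\in,\delta,A)$ in parameters from $V_\delta$. Call $\mu$ \emph{$\beta$-reflecting} iff it is $t_\beta$-strong up to every ordinal below $\delta$. Such $\mu$ are unbounded in $\delta$. Fix $\nu_0>0$ and $\nu_1>\nu_0+1$ with $t_{\nu_0}=t_{\nu_1}$. The chain has models $N_{n+1}=\Ult(N_{n-1},E_n)$, where $N_{-1}=N_0=N$, and all its finite stage maps fix $\delta$. Write $t_\beta^n$ for the theory as defined in $N_n$ from $i_{0n}(A)$.

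At stage $n$ we have $\mu_n,\beta,\beta'$ such that $\mu_n$ is $\beta'$-reflecting in $N_n$ and
\[t_\beta^{n-1}\cap V_{\mu_n}=t_{\beta'}^n\cap V_{\mu_n}.\]
For even $n$ we have $\beta'=i_{0n}(\nu_1)$. For odd $n$ we have $\beta=i_{0,n-1}(\nu_0)+1$, so $\beta'$ is also a successor greater than $1$. We start with $\beta=\beta'=\nu_1$ and $\mu_0>\kappa$.

Let $\xi'=i_{0n}(\nu_0)+1$ for even $n$, and $\xi'=\beta'-1$ for odd $n$. Choose $\mu_{n+1}<\delta$ which is $\xi'$-reflecting in $N_n$ and exceeds $\mu_n$, $i_{0n}(\epsilon_n)$ and all earlier lengths. Choose a nice $E_n\in N_n$ with critical point $\mu_n$ and length in $(\mu_{n+1},\delta)$, which is $t_{\beta'}^n$-strong up to its length. Let $i:N_{n-1}\to N_{n+1}$ be the ultrapower map. Then $t_{i(\beta)}^{n+1}$ agrees with $t_{\beta'}^n$ below $\lh(E_n)$. The latter theory asserts that for some $\xi$, $\mu_{n+1}$ is $\xi$-reflecting and $t_\xi\cap V_{\mu_{n+1}}$ equals the parameter $t_{\xi'}^n\cap V_{\mu_{n+1}}$. For odd $n$, it asserts this of the largest $\xi$ for which $V_{\delta+\om\xi}$ exists. So there is such a $\xi$ in $N_{n+1}$. For odd $n$ it is $i_{0,n+1}(\nu_0)$, which we may replace by $i_{0,n+1}(\nu_1)$. Continue with $(\xi',\xi)$ in place of $(\beta,\beta')$.

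Let $\Tt_2$ apply the same extenders to $M$. Since $V_\delta^M=V_\delta^N$ and $\delta$ is inaccessible in both models, the maps act on $V_\delta$ as before. Let $d$ be either cofinal branch. By the choice of the $\mu_n$, $i_d[\delta]\sub\delta$, so every element of $M_d$ is $i_d(j(f))(a)$ for some $f\in N$ and $a\in[\delta]^{<\om}$. Thus $M_d$ is the ultrapower of $N$ by the $(\kappa,\delta)$-extender derived from $i_d\circ j$. This extender is coded by $\bigcup_{n\in d}(i_{0n}(A)\cap V_{\mu_{n+1}})$, which is the same for both branches, by the agreement of the theories. So the two branch models are isomorphic.

If they were illfounded, then by absoluteness $M$ would contain a nice alternating chain on itself with both branches illfounded. This contradicts (a), applied in $M$.
\end{proof}

All parts of Theorem \ref{thm:main} are now proved.
\end{proof}

Together, (b) and (c) give the independence result.

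\begin{cor}
Let $\kappa$ be supercompact. Then $\CBH$ holds in an extension by a forcing of size $\kappa$, and fails in an extension by a forcing of size $<\kappa$. So no consistent large cardinal axiom above $\kappa$ which is preserved by small forcing decides $\CBH$.
\end{cor}

\begin{proof}
For the first extension, force $\PFA$ by Baumgartner's iteration and use \ref{thm:main}(b). For the second, apply \ref{thm:main}(c) to the least Woodin cardinal, which is below $\kappa$.
\end{proof}

\end{document}
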